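\documentclass[leqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\theoremstyle{plain}
\newtheorem{satz}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{kor}{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\V}{\mathbb V}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\m}{\mathfrak m}
\newcommand{\lp}{\preccurlyeq}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Sup-norms of newforms of arbitrary level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be an $L^2$-normalized holomorphic or Maa{\ss} newform of arbitrary level $N$. If its character is trivial, we prove $\|f\|_\infty\ll N^{-1/4-1/5000}$. For any even character we prove $\|f\|_\infty\ll N^{-1/4+\eps}$, which is best possible. Both bounds depend polynomially on the weight or the eigenvalue.
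\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a weight zero Hecke--Maa{\ss} newform, or $y^{k/2}$ times a holomorphic newform of even weight $k$, with level $N$ and even character $\chi$. We normalize it by
\[
\int_{\Gamma_0(N)\backslash\mathbb H}|f(z)|^2\,\frac{dx\,dy}{y^2}=1.
\]
Put $t^*=1+|t|$, where $1/4+t^2$ is the Laplace eigenvalue in the first case and $t=(k-1)/2$ in the second. We are interested in the size of $\|f\|_\infty$ as $N$ grows.

For square-free $N$, Blomer and Holowinsky \cite{BH} obtained
\begin{equation}\label{BH}
\|f\|_\infty\ll (t^*)^{11/2}N^{-1/37},
\end{equation}
a level aspect counterpart of the theorem of Iwaniec and Sarnak \cite{IS}. Harcos and Templier \cite{HT} lowered the exponent to $-1/6+\eps$. Khayutin, Nelson and Steiner \cite{KNS} then replaced the amplified second moment by a fourth moment, which they expressed as the norm of a theta function. This gave
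\begin{equation}\label{KNS}
\|f\|_\infty\ll_{t,\eps}N^{-1/4+\eps}
\end{equation}
for square-free $N$ and trivial $\chi$. The dependence on the eigenvalue was made polynomial in \cite{St}. The underlying fourth moment bound is sharp, so \eqref{KNS} is all that it can give.

For general $N$, let $N_0^2$ be the largest square dividing $N$. Saha \cite{Sa} proved a bound for Maa{\ss} forms that reads $(NN_0)^{-1/6+\eps}$ when $\chi$ is trivial. Comtat \cite{Co} obtained $N_0^{-1/2}N^{\theta+\eps}$ for all $\chi$, where $\theta\le 7/64$ is an exponent towards the Ramanujan conjecture. For high powers of a fixed prime one can go below $-1/4$, see \cite{AT} and, on compact surfaces, \cite{HS}. In the opposite direction, Templier \cite{Te} showed that
\begin{equation}\label{lower}
\|f\|_\infty\gg_\eps N^{-1/4-\eps}
\end{equation}
if $k=2$, $N$ is a square and $\chi$ is primitive.

Our main result improves \eqref{KNS} by an explicit power, with no hypothesis on the level.

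\begin{satz}
Let $N\ge1$ be any integer, and let $f$ be an $L^2$-normalized newform of level $N$ and trivial character. Then
\[
\|f\|_\infty\ll (t^*)^{A}N^{-\frac14-\frac1{5000}}.
\]
The exponent $A$ and the implied constant are absolute.
\end{satz}

Interpolation with the $L^2$-norm gives

\begin{kor}
For $f$ as in Theorem 1 and $p\ge2$ one has $\|f\|_p\ll_t N^{-(\frac14+\frac1{5000})\frac{p-2}{p}}$.
\end{kor}

By \eqref{lower}, Theorem 1 becomes false if all characters are admitted. In that generality we determine the correct exponent.

\begin{satz}
Let $f$ be an $L^2$-normalized newform of any level $N$ and any even character. Then
\[
\|f\|_\infty\ll_\eps (t^*)^{A}N^{-\frac14+\eps}
\]
for an absolute constant $A$.
\end{satz}

Exceptional eigenvalues are allowed in both theorems. The constant $1/5000$ has not been optimized. We do not obtain a saving over $-1/4$ for square-free $N$ and non-trivial $\chi$. The bound $N^{-1/2+\eps}$ suggested in \cite{BH}, which would imply the Lindel\"of hypothesis in the level aspect, also remains open for square-free $N$.

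Here is an outline of the proof. As in \cite{KNS}, $|f(z)|^2$ is the inner product of a vector in the representation of $f$ with a theta function $\Theta$. To amplify this identity one needs the Hecke translates of $\Theta$ to be almost orthogonal. We regard $\Theta$ as the restriction of a theta function on $SL_2\times Sp_6$ to a closed $SL_2$-orbit of volume about $N$. By the spectral gap, inner products on this orbit can be read off from the Hecke neighbours of one typical point. By the pigeonhole principle, two typical points have almost the same neighbours in the larger space. This makes the inner products almost invariant under multiplication of the Schwartz function by $e(Z[x]/\ell)$, for a new quadratic form $Z$. We then restrict the amplifier to matrices with $\ell\nmid Z[x]$, which kills the off-diagonal terms. At a suitable near-maximum of $|f|$, the restricted amplifier still detects $f$.

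Deriving extra invariance from two nearby generic points is an idea of Ratner, made effective by Einsiedler, Margulis and Venkatesh \cite{EMV}; see \cite{ELMW} for a general adelic theorem. We use this idea, but no equidistribution theorem.

Sections 2--4 contain the preliminary estimates. The amplifier is constructed in Section 5 and the extra invariance in Section 6. Theorem 1 follows in Section 7. Section 8 proves Theorem 2 and is independent of Sections 5--7. We write $X\lp Y$ for $|X|\ll_\eps N^\eps(t^*)^{C}Y$ with an absolute constant $C$. The values of $\eps$ and $C$ may vary from line to line.

\section{Newforms and Fourier expansion}

Let $H=SL_2$, $\Gamma=\Gamma_0(N)$ and $[H]=H(\Q)\backslash H(\A)$. We use the probability measure $\nu$ on $[H]$ and on $\Gamma\backslash H(\R)$. We write $\mathbf n(u)$, $\mathbf n^-(u)$ for the upper and lower unipotent matrices, and put $\mathbf a(y)=\mathrm{diag}(y,1)$ and $\mathbf a_v=\mathrm{diag}(v^{1/2},v^{-1/2})$.

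Let $\pi$ be the representation generated by $f$, with Hecke eigenvalues $\lambda(m)$. Let $\varphi\in\pi$ be the lift of $f$, rescaled so that $\int|\varphi|^2d\nu=1$. Thus $\|f\|_\infty\ll N^{-1/2}\|\varphi\|_\infty$. We have
\[
\varphi(g)=\rho\sum_{m\in\Q^\times}\prod_vW_v(\mathbf a(m)g_v),
\]
where $W_p(1)=1$ for $p\nmid N$, and $W_v$ for $v\mid N\infty$ is a unit vector for the invariant inner product $\int W(\mathbf a(y))\overline{W'(\mathbf a(y))}\,d^\times y$. By \cite{HL} we have $\rho\lp1$.

We also need a unit vector $F\in\pi$ of non-zero weight that is new at all finite places. If $f$ is holomorphic, let $F=\varphi$. Otherwise let $F$ have weight $\pm2$, with the sign chosen so that its archimedean Whittaker function $W_F$ has at least half of its mass on $y>0$. One has (see \cite[\S3.2]{MV})
\begin{equation}\label{whit}
W_\infty(\mathbf a(y)),\ W_F(\mathbf a(y))\lp\min(|y|^{1/4},|y|^{-10}).
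\end{equation}
Li's bound \cite{Li}, applied to the Rankin--Selberg square of $1\boxplus\mathrm{Ad}\,\pi$, gives
\begin{equation}\label{fourth}
\sum_{m\le X,\ (m,N)=1}|\lambda(m)|^4\ll_\eps X(XNt^*)^\eps .
\end{equation}
The same holds for every cuspidal representation, with its own conductor and parameter.

Let $T_\ell$ be the Hecke operator, normalized by $\ell^{-1/2}$, and let $\Omega$ be the Casimir operator. For a prime $q$, let $\mathcal T_q$ be the average of the right translates by $H(\Z_q)\,\mathrm{diag}(q,q^{-1})H(\Z_q)$.

\begin{lemma}
Fix $C\ge1$. Let $U$ be a smooth function on $[H]$ of mean zero and level $M\le N^C$, and put $B^2=\|U\|_2^2+N^{-C}\|\Omega U\|_2^2$. Let $X\le N$. Summing over primes in $[X,2X]$ not dividing $M$, we have
\[
\sum_q\|\mathcal T_qU\|_2^2\lp B^2/X .
\]
If $U$ is a function on $\Gamma\backslash H(\R)$ and $M=N$, then also $\sum_\ell(\|T_\ell U\|_2^2+\|T_\ell^2U\|_2^2)\lp XB^2$.
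\end{lemma}

\textbf{Proof.} Decompose $U$ spectrally. On a representation with Hecke eigenvalues $\lambda'$, the operator $\mathcal T_q$ acts by $(|\lambda'(q)|^2-1-1/q)/(q+1)$. Now apply \eqref{fourth} to the cusp forms and $|\lambda'(q)|\le2$ to the Eisenstein series. \qed

\medskip
Let $\mathrm{ht}(\tau)$ be the largest imaginary part in $SL_2(\Z)\tau$. For $h\in H(\R)$ put $y(h)=\max_{d\mid N}\mathrm{ht}(d\cdot hi)$.

\begin{lemma}
We have $\int y^{1+\eps}|F|^2d\nu\lp1$.
\end{lemma}

\textbf{Proof.} Bound $\mathrm{ht}(d\tau)^{1+\eps}$ by the level one Eisenstein series $E(d\tau,1+\eps)$ and unfold. By \eqref{whit} and \eqref{fourth}, the factor $|\rho|^2$ and the places not dividing $N$ contribute $\lp1$. The factor at $p\mid N$ is an average of integrals $\int|W(\mathbf a(y))|^2|y|^\eps d^\times y$, where $W$ is a unit vector fixed by the principal congruence subgroup of level $N$. The integrand is supported on $|y|_p\le|N|_p^{-1}$, so this factor is at most $|N|_p^{-\eps}$. \qed

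\medskip
Let $V=M_2(\Q)$, with the quadratic form $\det$ and the bilinear form $(x,x')=\mathrm{tr}(x\bar x')$, where the bar is the adjugate. For $d\mid N$ put
\[
R(d)=\begin{pmatrix}\Z&d^{-1}\Z\\ Nd^{-1}\Z&\Z\end{pmatrix},\qquad R=R(1),\qquad R^*=R(N).
\]
The lattice $R(d)=R^*\cap d^{-1}R$ has covolume $N/d^2$, and its dual is $R(N/d)$. Given $\sigma\in H(\R)$, let $|x|$ be the Frobenius norm of $\sigma^{-1}x\sigma$. We measure the distance of $\sigma$ from the cusps by
\[
\kappa=\kappa(\sigma)=\min\big(\{1\}\cup\{d|x|^2:\ d\mid N,\ 0\ne x\in R(d)\}\big).
\]
For small $\kappa$ we use the Fourier expansion, following \cite{Sa, Co}.

\begin{lemma}
If $\kappa<1/2$, then $|\varphi(\sigma)|^2\lp N^{1/2}$. If in addition $\chi$ is trivial, then
\[
|\varphi(\sigma)|^2\lp(\kappa N)^{1/2}+N^{3/8}.
\]
\end{lemma}

\textbf{Proof.} Let $x\in R(d)$ attain $\kappa$. Since $\mathrm{tr}\,x\in\Z$ and $\det x\in d^{-1}\Z$, both vanish, so $x$ is nilpotent and determines a cusp. Atkin--Lehner matrices normalize each $R(d)$ and permute the newforms of level $N$ up to scalars, preserving triviality of the character. Hence we may assume that the cusp is $a/c$ with $c\mid N\mid c^2$. Put $D=N/c\le N^{1/2}$. If $\gamma\in SL_2(\Z)$ has first column $(a,c)$, then
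\begin{equation}\label{unip}
\gamma\mathbf n(u)\gamma^{-1}=1+u\begin{pmatrix}-ac&a^2\\-c^2&ac\end{pmatrix}.
\end{equation}
Now $x$ is $u$ times the last matrix, where $du,cu\in\Z$. Moreover $|x|=|u|/y_0$ with $y_0=\Im(\gamma^{-1}\sigma i)$. Hence $\kappa\ge1/(cy_0^2)$, that is,
\begin{equation}\label{X}
X:=\max(1,1/y_0)\le\max(1,(\kappa N/D)^{1/2}).
\end{equation}

Write $\Z_N=\prod_{p\mid N}\Z_p$ and $w(y)=\prod_{p\mid N}|W_p(\mathbf a(y)\gamma^{-1})|^2$. Then $\mu=w\,d^\times y$ is a probability measure, and $w$ is invariant under the group $\mathcal U$ of units $\equiv1\pmod D$. For $u\in\Z_N$ the matrices \eqref{unip} act on $\prod W_p$ by a character that is trivial on $D\Z_N$. So $w$ is supported on a coset $\beta+\Z_N$, where $\beta$ has denominator $D'\mid D$. If $\chi$ is trivial, then $\beta=0$.

Write $m\in\beta+\Z$ as $m_0m_1$, where $m_0>0$ is composed of primes dividing $N$ and the integer $m_1$ is coprime to $N$. By \eqref{whit},
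\[
\varphi(\sigma)\lp\sum_{m\neq0}|\lambda(m_1)|\,|m_1|^{-1/2}w(m)^{1/2}(1+|m|/X)^{-10}.
\]
We treat $|m|\le X$. For $|m|\asymp2^jX$ one replaces $X$ by $2^jX$ and gains $2^{-10j}$. There are $\lp X^\eps$ values of $m_0$, and we fix one. By the invariance of $w$,
\begin{equation}\label{wsum}
\sum_{|m_1|\le Y}w(m)\le(D+2Y)\,\mu\Big(\bigcup_{|m_1|\le Y}m\,\mathcal U\Big).
\end{equation}
The variable $m_1$ lies in one class modulo $D'$ and satisfies $|m_1|\le XD'$. By \eqref{fourth} and Cauchy--Schwarz, the sum of $|\lambda(m_1)|^2/|m_1|$ over $|m_1|\asymp Y$ in this class is $\lp Y^{-1/2}+D'^{-1/2}$. A second application of Cauchy--Schwarz and \eqref{X} give
\[
|\varphi(\sigma)|^2\lp\max_{1\le Y\le XD'}(Y^{-1/2}+D'^{-1/2})(D+Y)\ll D+XD^{1/2}\ll N^{1/2}.
\]

Now let $\chi$ be trivial and $D_1=D/(D,2)$. We claim that
\begin{equation}\label{muhat}
\sum_{u\in D_1^{-1}\Z/\Z}|\hat\mu(u)|^2\lp1 .
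\end{equation}
Granting this, Parseval shows that $O(X)$ classes modulo $D_1$ have $\mu$-measure $\lp\min(1,(X/D)^{1/2})$. Then \eqref{wsum} yields $|\varphi(\sigma)|^2\lp X+(XD)^{1/2}$, and \eqref{X} finishes the proof.

The number $\hat\mu(u)$ is the product of the matrix coefficients of the $W_p$ at \eqref{unip}. Let $p\mid D_1$. Then $p^2\mid N$, so $|W_p(\mathbf a(y))|$ is the characteristic function of $\Z_p^\times$. Let $v_p(u)=-i$ with $1\le i\le v_p(D_1)$. One of $1\pm acu$ is a unit, and after changing the sign of $u$ we may assume that $1-acu$ is. Up to diagonal unit matrices on both sides, \eqref{unip} then equals $\mathbf n^-(c^2p^{-i})\mathbf n(b)$ with $b=-a^2p^iu^2$. The matrix coefficient is therefore $\langle\pi(\mathbf n(b))W_p,W'\rangle$ for a unit vector $W'$ independent of $u$. By Parseval, the sum of the squared moduli over $b\in p^{-i}\Z_p/\Z_p$ is at most $2$. The map $u\mapsto b$ is at most four-to-one modulo $\Z_p$. So each $i$ contributes $O(1)$, and \eqref{muhat} follows. \qed

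\section{Theta functions}

We use the Weil representation $\omega$ of \cite{We}. Let $\V=V\oplus V$, with the symplectic form $(x,y')-(y,x')$. Groups act on $\V$ from the right. The decomposition $V=\Q\oplus V^0$ into scalar and traceless matrices gives $\V=\V_1\oplus\V_3$. The group $H$ acts on row vectors $(x,y)$ and is contained in
\[
G=Sp(\V_1)\times Sp(\V_3)\cong SL_2\times Sp_6 .
\]
The metaplectic cover splits over $H$, and $\omega(\mathbf n(u)\mathbf a_v)\Phi(x)=v\,e(u\det x)\Phi(\sqrt v\,x)$.

We call a Schwartz function $\Phi$ on $M_2(\R)$ \emph{admissible} if each of its seminorms is bounded polynomially in $t^*$. Let $\xi(x)=\chi(x_{22})$ for $x\in R$, with $\chi$ regarded as a character modulo $N$. If $\chi$ is trivial, we also allow $\xi=1$. Put
\[
\Theta(h;\sigma_1,\sigma_2)=N^{1/2}\sum_{x\in R}\xi(x)\,\omega(h)\Phi(\sigma_1^{-1}x\sigma_2).
\]

\begin{lemma}
There is an admissible $\Phi$, of the same weight as $F$ under $\omega$, such that
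\[
\int\Theta(h;\sigma_1,\sigma_2)\overline{F(h)}\,d\nu(h)=c\,\varphi(\sigma_1)\overline{\varphi(\sigma_2)},\qquad c^{-1}\lp N^{1/2}.
\]
\end{lemma}

\textbf{Proof.} Let $\Phi$ be supported on $\det>0$ and given by
\[
\Phi(\sqrt v\,g)=b(v)W_F(\mathbf a(v))\,b'(g)\overline{\langle\pi(g)\varphi,\varphi\rangle}\qquad(v>0,\ g\in H(\R)).
\]
Here $b,b'\ge0$ are smooth cutoffs. The function $b$ equals $1$ on $[(2t^*)^{-C},(2t^*)^C]$, and $b'$ is fixed, bi-$SO(2)$-invariant and equal to $1$ near the identity.

Shimizu's theorem (\cite{Sh}, see also \cite{Wa}) states that the global theta correspondence for $GL_2\times GSO(V)$ maps $\pi$ into $\pi\otimes\bar\pi$, and $\pi\otimes\bar\pi$ into $\pi$. By the uniqueness of newvectors, the asserted identity holds with some constant $c$. Moreover $c=\langle F',F\rangle$, where
\[
F'=\iint\Theta(\,\cdot\,;\sigma_1,\sigma_2)\overline{\varphi(\sigma_1)}\varphi(\sigma_2)\,d\nu\,d\nu
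\]
is a vector in $\pi$ that is new at all finite places. The coefficient of $e(-u)$ in $F'(\mathbf n(u)\mathbf a_v)$ vanishes. Unfolding the sum over $\det x=1$, the coefficient of $e(u)$ is
\[
\frac{N^{1/2}v}{\mathrm{vol}(\Gamma\backslash H(\R))}\int_{H(\R)}\Phi(\sqrt v\,g)\langle\pi(g)\varphi,\varphi\rangle\,dg .
\]
Since $|W_p(1)|\le1$, we obtain
\[
|c|\ge\frac{N^{1/2}}{|\rho|\,\mathrm{vol}(\Gamma\backslash H(\R))}\int b(v)|W_F(\mathbf a(v))|^2dv\int b'(g)|\langle\pi(g)\varphi,\varphi\rangle|^2dg .
\]
Both integrals are $\gg(t^*)^{-O(1)}$. For the first this follows from \eqref{whit}. For the second, the matrix coefficient equals $1$ at the identity and has polynomially bounded derivatives. Finally, projecting $\Phi$ to the weight of $F$ affects neither $c$ nor admissibility. \qed

\medskip
Fix $\sigma$, and hence a Euclidean norm on $\V\otimes\R$. The lattice $\cL=R\oplus R^*$ is self-dual for the symplectic form and stable under $\Gamma$. For $g\in G(\R)$ let
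\[
\alpha(g)=\#\{w\in\cL:|wg|\le1\},\qquad \m(g)=\min_{0\ne w\in\cL}|wg| .
\]
Vectors of $\cL g$ shorter than $1$ span an isotropic subspace, because their symplectic products are integers. Let $K=\prod K_p$ be the stabilizer of $\cL\otimes\hat\Z$ in $G(\A_f)$, and let $\Delta=G(\Q)\cap K$. By strong approximation, $\alpha$ and $\m$ are functions on $G(\Q)\backslash G(\A)/K=\Delta\backslash G(\R)$.

Let $n$ be a power of a prime $\ell\nmid2N$. Let $\mathcal S_n$ be the space of functions on $R/nR$, with $\|\phi\|^2=n^{-4}\sum|\phi|^2$. To $\phi\in\mathcal S_n$ we attach the adelic theta function $\Theta_\phi$ for the additive character $x\mapsto e(x/n)$ and the Schwartz function $N^{1/2}n^{-1}\Phi(\sigma^{-1}x\sigma/\sqrt n)\otimes\phi$. On $H(\R)$ it equals
\[
\Theta_\phi(h)=N^{1/2}n^{-1}\sum_{x\in R}\phi(x)\,\omega(h)\Phi(\sigma^{-1}x\sigma/\sqrt n).
\]
We recall its standard properties. Each $\Theta_\phi$ restricts to a function on $[H]$, and each product $\Theta_\phi\overline{\Theta_{\phi'}}$ is a function on $G(\Q)\backslash G(\A)$, also when $n\ne n'$. Right translation by $K_\ell$ acts on $\phi$ by a unitary representation of $G(\Z/n\Z)$. The groups $K_p$ with $p\nmid2n$ act trivially, and so does $K_2\cap H(\Q_2)$. A subgroup $J_2\subset K_2$ of bounded index fixes all products $\Theta_\phi\overline{\Theta_{\phi'}}$.

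The next lemma is a familiar type of majorant, cf.\ \cite{Go}.

\begin{lemma}
Let $\Phi$ be admissible and let $\phi$ run through an orthonormal basis of $\mathcal S_n$. For $g\in G(\R)$,
\[
\sum_\phi|\Theta_\phi(g)|^2\lp n^4\min\big(\alpha(g),\,1+n^{-2}\m(g)^{-4}\big).
\]
For $n=1$ the bound $\alpha(g)$ remains valid if an additive character of $R$ is inserted in the series.
\end{lemma}

\textbf{Proof.} Put $\Psi(x)=\Phi(\sigma^{-1}x\sigma)$ and $A_\Psi(x,y)=\int\Psi(u+x)\overline{\Psi(u)}e((u,y))\,du$. This is a Schwartz function on $\V\otimes\R$, and $|A_{\omega(g)\Psi}(w)|=|A_\Psi(wg)|$. Use the basis of point masses, open the square and apply Poisson summation. The left hand side becomes $n^4\sum_{w\in\cL}A_{\omega(g)\Psi}(\sqrt n\,w)$. An additive character only introduces phases here. The sum is $\lp\#\{w:|wg|\le n^{-1/2}\}$, and at most four successive minima of $\cL g$ are less than $1$. \qed

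\section{Counting lattice points}

In this section we assume $\kappa\ge1/N$. The \emph{rank} of $w=(x,y)$ is the dimension of the span of $x$ and $y$. Let $\beta_r(h)$ be the number of $w\in\cL$ of rank two with $|wh|\le r$. The following lemma plays the role of the matrix counts in \cite{KNS}.

\begin{lemma}
Let $h\in H(\R)$, $0<r\le1$ and $Y\ge1$.
\begin{itemize}
\item[(a)] Every $w\in\cL$ of rank one satisfies $|wh|^2\ge\kappa/y(h)$. Moreover $\m(h)^2\ll N^{1/2}/y(h)$.
\item[(b)] $\int\beta_r\,d\nu\lp r^4/\kappa$.
\item[(c)] $\int_{y\le Y}\alpha\,d\nu\lp1/\kappa+Y/N$.
\end{itemize}
\end{lemma}

\textbf{Proof.} Let $\mu_1,\dots,\mu_4$ be the successive minima of $R(d)$. We have $\mu_1^2\ge\kappa/d$ and $\prod\mu_i\asymp N/d^2$. By duality, $\mu_4^{-2}\gg\kappa d/N$. Summing dyadically, we find
\begin{equation}\label{basic}
\frac1d\sum_{\substack{x\in R(d)\\0<|x|\le X}}\frac1{|x|^2}\lp\frac1\kappa+X\Big(\frac d{\kappa N}\Big)^{1/2}+\frac{X^2d}N\ll\frac1\kappa+\frac{X^2d}N .
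\end{equation}

(a) The vectors of rank one are $w=(ax,bx)$ with coprime integers $a,b$ and $0\neq x\in R(d)$, where $d=(a,N)$. We have $|wh|=|x|\,|(a,b)h|$. The minimum of $|(a,b)h|^2$ over non-zero pairs with $d\mid a$ is $d/\mathrm{ht}(d\cdot hi)$. Both claims now follow from $\kappa/d\le\mu_1^2\ll N^{1/2}/d$.

(b) Fix a plane $P\subset V$. Choose a basis $p_1,p_2$ of $R\cap P$ such that $p_1/d_1,p_2/d_2$ is a basis of $R^*\cap P$, with $d_1\mid d_2\mid N$. Put $d=d_2/d_1$ and $\zeta_P=p_1\wedge p_2/d_2$. The vectors of $\cL$ spanning $P$ are
\[
(x,y)=(p_1,p_2/d)\,M\,\mathrm{diag}(1,1/d_1),\qquad M\in M_2(\Z),\quad d\mid M_{21},\quad m=\det M\ne0,
\]
and $x\wedge y=m\zeta_P$. The set of $h$ with $|(x,y)h|\le r$ has volume $\ll r^2/|m\zeta_P|$, and it is empty unless $|m\zeta_P|\le r^2$. In the right $SL_2(\Z)$-orbit of $\left(\begin{smallmatrix}m_1&*\\0&m_2\end{smallmatrix}\right)$, the proportion of matrices with $d\mid M_{21}$ is at most $|m_2|/d$. Given $m_1,m_2$, there are $|m_1|$ such orbits. By unfolding, $P$ contributes $\lp r^4/(d|\zeta_P|^2)$ to the integral if $|\zeta_P|\le1$, and nothing otherwise.

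The map $x\wedge y\mapsto(x\bar y-y\bar x,\ \bar xy-\bar yx)$ is an isomorphism $\wedge^2V\to V^0\oplus V^0$ that preserves norms up to absolute constants. The two components of the image of $\zeta_P$ have equal determinant. They lie in $R(d)$, because $R^*$ is an $R$-bimodule and the product of two elements of $R\cap d_1R^*$ lies in $d_1R$. Their sum $u$ and their difference $v$ are therefore orthogonal vectors in $R^0(d):=R(d)\cap V^0$. It remains to show, for each $d\mid N$, that
\[
\sum\frac1{|u|^2+|v|^2}\lp\frac d\kappa,
\]
where the sum is over orthogonal $u,v\in R^0(d)$ of length $O(1)$, not both zero.

The terms with $u=0$ or $v=0$ are covered by \eqref{basic}. For the others it suffices to bound $\sum(|u||v|)^{-1}$ over primitive $u,v$ with $|u|\le|v|$. Let $\delta_u$ be the covolume of $R^0(d)\cap u^\perp$. This plane lattice has $O(1+B^2/\delta_u)$ primitive vectors of length at most $B$, so the sum is $\ll\sum_u(|u|^{-2}+(|u|\delta_u)^{-1})$. The first part is again covered by \eqref{basic}.

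For the second part, let $x$ generate $R\cap\Q u$ and let $x/k$ generate $R^*\cap\Q u$, so that $k\mid N$. Then $u=\pm x/(k,d)$. Using the primitive vector of the dual lattice on the same line, we get $\delta_u\asymp Nd^{-2}|x|/(k,N/d)$. Hence
\[
\frac1{|u|\delta_u}\asymp\frac{d^2(k,d)(k,N/d)}{N|x|^2}\le\frac dk\,\frac1{|x/k|^2}.
\]
Since $x/k\in R(k)$ has length $O(1)$, an application of \eqref{basic} for each $k$ completes the proof of (b).

(c) By (b) we need only count vectors of rank one. In the notation of (a), the conditions $y(h)\le Y$ and $|wh|\le1$ force $|x|^2\le Y/d$. For fixed $x$, the mean number of coprime pairs with $d\mid a$ and $|(a,b)h|\le1/|x|$ is $\ll1/(d|x|^2)$. Now use \eqref{basic}. \qed

\begin{lemma}
For $0<r\le\kappa/4$ we have
\[
\int_{\m\le r}\alpha^{1/2}|F|\,d\nu\lp(r/\kappa)^{1/2}+N^{-1/2}.
\]
\end{lemma}

\textbf{Proof.} Put $Y_0=\kappa/(4r^2)$. By Lemmas 2 and 6(c), the region $y\asymp Y$ contributes $\lp(1/\kappa+Y/N)^{1/2}Y^{-1/2-\eps}$. The sum over dyadic $Y\ge Y_0$ is $\lp r/\kappa+N^{-1/2}$.

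Now let $y(h)<Y_0$ and $\m(h)\le r$. By Lemma 6(a), all vectors of rank one are longer than $2r$. Put $\cL_j=\cL\cap\V_j$, with counting functions $\alpha_j$. Since $2\cL\subset\cL_1\oplus\cL_3$, we have $\alpha\ll\alpha_1\alpha_3\ll y^{1/2}\alpha_3$. For the same reason, every non-zero vector of length at most $r$ lies in $\cL_3$, and it has rank two. At most three successive minima of $\cL_3h$ are less than $1$, so $\alpha_3\ll r^{-3}\beta_r$. By Lemmas 2 and 6(b), this region contributes
\[
\ll\Big(\int r^{-3}\beta_r\,d\nu\Big)^{1/2}\Big(\int y^{1/2}|F|^2d\nu\Big)^{1/2}\lp(r/\kappa)^{1/2}.
\]
\qed

\section{Amplification}

In Sections 5--7 the character is trivial and $\xi=1$. By Theorem 2 we may assume that $N$ is large and $t^*\le N^{\eps_0}$, for a sufficiently small absolute $\eps_0>0$. We suppose that
\begin{equation}\label{suppose}
S:=\|\varphi\|_\infty\ge N^{1/4-1/5000}
\end{equation}
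and derive a contradiction. Put
\[
L=N^{1/620},\qquad r=L^{-5}.
\]
For a prime $\ell\nmid N$ let $\delta_1,\dots,\delta_{\ell+1}$ represent $\Gamma\backslash\{\delta\in R:\det\delta=\ell\}$. Write $\sigma_i=\ell^{-1/2}\delta_i\sigma$, $\varphi_i=\varphi(\sigma_i)$ and $\varphi_0=\varphi(\sigma)$. Thus $\sum_{i\ge1}\varphi_i=\ell^{1/2}\lambda(\ell)\varphi_0$.

\begin{lemma}
There is a point $\sigma$ with $|\varphi_0|\gg S$ and $\kappa\ge L^{-1/2}$, and a set $\mathcal P$ of $\gg L/\log L$ primes in $[L,2L]$ not dividing $N$, such that
\begin{equation}\label{neighbours}
\frac1{\ell+1}\sum_{i\ge1}|\varphi_i|^2\le\frac14|\varphi_0|^2\qquad(\ell\in\mathcal P).
\end{equation}
\end{lemma}

\textbf{Proof.} By Lemma 3 and \eqref{suppose}, every point with $|\varphi|\gg S$ has $\kappa^{-1}\lp N^{1/1250}$, and hence $\kappa\ge L^{-1/2}$. Let $E_j=\{|\varphi|\ge8^{-j}S\}$. The derivatives of $\varphi$ are $\ll(t^*)^CS$, so $E_1$ contains a ball of radius $\gg(t^*)^{-C}$ about a maximum. This ball maps to $\Gamma\backslash H(\R)$ with multiplicity $O(\kappa^{-2})$. Therefore $\nu(E_1)\ge N^{-2}$, and there is $j\le5000$ with $\nu(E_{j+1})\le L^{1/4}\nu(E_j)$. Also $\nu(E_{j+1})\ll S^{-2}=o(1)$.

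Let $T$ be the mean of $\ell^{1/2}(\ell+1)^{-1}T_\ell$ over the primes $\ell\nmid N$ in $[L,2L]$. By \cite{KS} it has norm at most $L^{-1/4}$ on functions of mean zero. Hence
\[
\int_{E_j}T1_{E_{j+1}}\,d\nu\le\nu(E_j)\nu(E_{j+1})+L^{-1/8}\nu(E_j)=o(\nu(E_j)).
\]
Choose $\sigma\in E_j$ with $T1_{E_{j+1}}(\sigma)=o(1)$. Then $T|\varphi|^2(\sigma)\le\frac1{32}|\varphi_0|^2$, so \eqref{neighbours} holds for at least $7/8$ of the primes. \qed

\medskip
We fix this $\sigma$. Let $\psi_0:[0,\infty)\to[0,1]$ be smooth, equal to $0$ on $[0,1/2]$ and to $1$ on $[1,\infty)$. Put
\[
\psi(g)=\prod_{0\ne w\in\cL}\psi_0(|wg|/r).
\]
This function vanishes for $\m\le r/2$ and equals $1$ for $\m\ge r$. Its derivatives are bounded, since on its support only $O(1)$ factors differ from $1$. By Lemma 6(a), we have $y(h)\le N$ whenever $\m(h)\gg L^{-7}$.

As in \cite{IS}, we use primes and their squares. For $\ell\in\mathcal P$ define $n=n_\ell$ and $\phi_\ell\in\mathcal S_n$ by
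\[
\begin{array}{lll}
n=\ell, &\phi_\ell=\ell^{1/2}\sum_j1_{R\delta_j},&\text{if }|\lambda(\ell)|\ge1/2,\\[1mm]
n=\ell^2,&\phi_\ell=\ell\sum_{i,j}1_{\bar\delta_iR\delta_j},&\text{if }|\lambda(\ell)|<1/2.
\end{array}
\]
In the first case $\phi_\ell=\ell^{1/2}(1_{\ell\mid\det}+\ell1_{\ell R})$. In the second case $\phi_\ell$ equals $\ell$ on a set of density $O(\ell^{-2})$ outside $\ell R$, is $O(\ell^2)$ on $\ell R\setminus\ell^2R$, and is $O(\ell^3)$ on $\ell^2R$. So $\|\phi_\ell\|\ll1$ in both cases.

The formula for $\omega(\mathbf n(u)\mathbf a_v)$ gives Eichler's commutation relation: $T_\ell$ acts on $\Theta(h;\sigma_1,\sigma_2)$ in the same way in each of the three variables. With $\Theta=\Theta(\,\cdot\,;\sigma,\sigma)$ we therefore have
\begin{equation}\label{eichler}
\Theta_{\phi_\ell}=T_\ell\Theta\quad\text{if }n=\ell,\qquad\Theta_{\phi_\ell}=T_\ell^2\Theta\quad\text{if }n=\ell^2.
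\end{equation}

\begin{lemma}
Let $\ell\in\mathcal P$, and let $Z[x]$ be a quadratic form on $R/\ell R$ that is not a multiple of $\det$. Let $\phi_\ell^Z$ be the restriction of $\phi_\ell$ to $\{x:\ell\nmid Z[x]\}$. Then
\[
\Big|\int_{[H]}\psi\,\Theta_{\phi_\ell^Z}\bar F\,d\nu\Big|\gg|c|S^2 .
\]
\end{lemma}

\textbf{Proof.} We first omit $\psi$, and consider the $H(\Z_\ell)$-invariant functional $I(\phi)=c^{-1}\int\Theta_\phi\bar F\,d\nu$.

Let $M_1,M_2$ be lattices that are self-dual at $\ell$ for the form $\det/n$, and suppose that $M_1\cap M_2$ has index $\ell$ in both. Then
\begin{equation}\label{average}
\int_{H(\Z_\ell)}k\cdot1_{M_1\cap M_2}\,dk=\frac{1_{M_1}+1_{M_2}}{\ell+1}.
\end{equation}
Indeed, $(M_1+M_2)/(M_1\cap M_2)$ is a hyperbolic plane. A partial Fourier transform turns the Weil representation into the linear action on $\F_\ell^2$. Up to a common factor, it maps $1_{M_1\cap M_2}$ to the characteristic function of a line, $1_{M_1}$ to $\ell1_{\{0\}}$, and $1_{M_2}$ to $1$. Averaging over the $\ell+1$ lines gives \eqref{average}.

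The lines of rank one matrices modulo $\ell$ are indexed by the pairs $(i,j)$. The line $(i,j)$ is the image of $\bar\delta_iR\cap R\delta_j$, and also of $\bar\delta_iR\delta_j$. On these lines $Z$ is a non-zero form of bidegree $(2,2)$. Its zero set $\mathcal Z$ thus consists of at most two full rows, at most two full columns, and a set with at most two points in each row and each column. In particular $|\mathcal Z|\ll\ell$.

Let $n=\ell$. By Lemma 4 and \eqref{average},
\[
I(\ell1_{\bar\delta_iR\cap R\delta_j})=\frac{\varphi_i\bar\varphi_0+\varphi_0\bar\varphi_j}{\ell+1}\ll\frac{S^2}\ell .
\]
From $\sum_j1_{\bar\delta_iR\cap R\delta_j}=1_{\bar\delta_iR}+\ell1_{\ell R}$ we get the same bound for $I(\ell1_{\ell R})$. Now $\phi_\ell-\phi_\ell^Z$ is a combination of these functions whose coefficients have absolute sum $O(\ell^{1/2})$. Hence
\[
I(\phi_\ell^Z)=\lambda(\ell)|\varphi_0|^2+O(\ell^{-1/2}S^2).
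\]

Let $n=\ell^2$. We apply \eqref{average} to $\bar\delta_iR\delta_j$ and $\ell R$. The $H(\Z_\ell)$-average of $\Theta_{\phi_\ell^Z}$ is then
\begin{equation}\label{square}
\frac1{\ell(\ell+1)}\sum_{(i,j)\notin\mathcal Z}\big(\ell\,\Theta(\,\cdot\,;\sigma_i,\sigma_j)-\Theta\big).
\end{equation}
Lemma 4 gives
\[
I(\phi_\ell^Z)=(\lambda(\ell)^2-1)|\varphi_0|^2-\frac1{\ell+1}\sum_{(i,j)\in\mathcal Z}\varphi_i\bar\varphi_j+O(S^2/\ell).
\]
By the Hecke relation, the full rows and columns contribute $O(\ell^{-1/2}S^2)$. By \eqref{neighbours}, the rest of $\mathcal Z$ contributes at most $\frac12|\varphi_0|^2$. Since $1-\lambda(\ell)^2\ge3/4$, we have $|I(\phi_\ell^Z)|\gg S^2$ in this case too.

It remains to insert $\psi$. The $H(\Z_\ell)$-average of $\Theta_{\phi_\ell^Z}$ is $\lp L^2\alpha^{1/2}$. For $n=\ell$ this is Lemma 5. For $n=\ell^2$, the lattice attached to $\Theta(\,\cdot\,;\sigma_i,\sigma_j)$ is $\ell^{-1}\bar\delta_i\cL\delta_j$, which is covered by $\ell^2$ cosets of $\cL$. The proof of Lemma 5 therefore gives $\Theta(\,\cdot\,;\sigma_i,\sigma_j)\lp\ell\alpha^{1/2}$, and we use \eqref{square}. By Lemma 7, inserting $\psi$ changes the integral by
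\[
\lp L^2\big((r/\kappa)^{1/2}+N^{-1/2}\big)\ll L^{-1/4}=N^{-1/2480}.
\]
This is negligible, because $(|c|S^2)^{-1}\lp N^{1/2500}$. \qed

\section{An extra invariance}

Let $\ell,\ell'\in\mathcal P$, $\phi\in\mathcal S_{n_\ell}$ and $\phi'\in\mathcal S_{n_{\ell'}}$. Put
\[
U_{\phi,\phi'}=\psi^2\Theta_\phi\overline{\Theta_{\phi'}},\qquad\Lambda^g(\phi,\phi')=\int_{[H]}U_{\phi,\phi'}(hg)\,d\nu(h)\qquad(g\in G(\R)),
\]
and $\Lambda=\Lambda^1$. We let $k\in K_\ell$ act on both arguments; on the second it acts trivially if $\ell'\ne\ell$. Every $\Lambda^g$ is invariant under $H(\Z_\ell)$. Let $\E$ denote the mean over the pairs with $\ell\ne\ell'$ plus the mean over the pairs with $\ell=\ell'$.

\begin{lemma}
There is an element $\gamma\in\Delta$ of height $N^{O(1)}$ that does not normalize $H$, and there are numbers $\eta_{\ell,\ell'}$ with $\E\,\eta_{\ell,\ell'}\lp L^{-3/4}$, such that
\[
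|\Lambda(k\phi,k\phi')-\Lambda(\phi,\phi')|\le\eta_{\ell,\ell'}\|\phi\|\|\phi'\|
\]
for all $\ell,\ell',\phi,\phi'$ and all $k\in\gamma H(\Z_\ell)\gamma^{-1}$.
\end{lemma}

\textbf{Proof.} Let $B_0$ be the unit ball in $G(\R)$, defined in orthonormal coordinates on $\V\otimes\R$, and let $B=B_0^{-1}B_0$. For a prime $q\nmid N$ in $[L^{17},2L^{17}]$ and $h\in[H]$ put
\[
\eta_{\ell,\ell'}(h)^2=\sum_{\phi,\phi'}\sup_{g\in B}\big|\mathcal T_qU_{\phi,\phi'}(hg)-\Lambda^g(\phi,\phi')\big|^2,
\]
where $\phi,\phi'$ run through orthonormal bases. By Sobolev's inequality, the supremum is bounded by integrals, over a slightly larger ball, of the same expression with $U$ replaced by derivatives $DU$ of bounded order. Differentiation replaces $\Phi$ by other admissible functions and $\psi^2$ by bounded functions with the same support. On this support, the two bounds in Lemma 5 are $\lp L^8\alpha$ and $\lp L^4r^{-4}=L^{24}$. By Lemma 6(c),
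\[
\sum_{\phi,\phi'}\int_{[H]}|DU_{\phi,\phi'}(hg)|^2d\nu(h)\lp L^{32}/\kappa\le L^{65/2}.
\]
We apply Lemma 1 to the functions $h\mapsto DU_{\phi,\phi'}(hg)$ minus their means. It shows that $q$ can be chosen so that
\[
\int_{[H]}\E\,\eta_{\ell,\ell'}(h)^2\,d\nu(h)\lp L^{65/2-34}=L^{-3/2}.
\]
By Lemma 6(a) and (b), the set $\{\m<1/N\}$ has measure $o(1)$. Hence there is a set of $h$ of measure at least $1/2$ on which $\m(h)\ge1/N$ and $\E\,\eta_{\ell,\ell'}(h)\lp L^{-3/4}$. We call these points typical, and represent them as $(h_\infty,h_f)$ with $h_f\in K\cap H(\A_f)$. Since $y(h)\ll N^3$ and $\kappa\ge1/N$, we may choose both $h_\infty$ and $\sigma$ in their $\Gamma$-cosets with entries $N^{O(1)}$.

Next we apply the pigeonhole principle. Let $R'=\Z\oplus R^0(1)$, which has index $2$ in $R$. In a symplectic basis of $R'\oplus R'^*$, the group $\Delta$ contains the principal congruence subgroup of level $4$ in $SL_2(\Z)\times Sp_6(\Z)$. Using Siegel sets, we can therefore cover $\{\m\ge1/N\}$ by $O(\log^4N)$ sets $\Delta g_iB_0$.

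Let $J_q\subset K_q$ be the preimage of $H(\Z/q^2)\cdot O(V^0)(\Z/q^2)$. It fixes every function $\mathcal T_qU_{\phi,\phi'}$. Since $\dim G=24$ and $\dim(H\times O(V^0))=6$, it has index $O(q^{36})$. Put $J=J_2J_q\prod_{p\nmid2q}K_p$.

For each typical $h$ choose $\delta\in\Delta$ and $i$ with $\delta h_\infty\in g_iB_0$, and label $h$ by $(i,\delta h_fJ)$. There are $\lp L^{612}$ labels, whereas $N=L^{620}$. Let $B_1$ be the projection of $B$ to $Sp(\V_1\otimes\R)=SL_2(\R)$. Each set $\Gamma h_\infty B_1$ has measure $O(1/N)$. So there are typical $h,h'$ with the same label and $h'_\infty\notin\Gamma h_\infty B_1$. They satisfy
\[
h'=\gamma h\,g\,j\qquad\text{with }\gamma\in\Delta,\ g\in B,\ j\in J .
\]
The real component of this identity shows that $\gamma$ has height $N^{O(1)}$.

We have $\mathcal T_qU_{\phi,\phi'}(h')=\mathcal T_qU_{j\phi,j\phi'}(hg)$, and hence
\[
|\Lambda(\phi,\phi')-\Lambda^g(j\phi,j\phi')|\le(\eta_{\ell,\ell'}(h)+\eta_{\ell,\ell'}(h'))\|\phi\|\|\phi'\| .
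\]
The second form is invariant under
\[
j_\ell^{-1}H(\Z_\ell)j_\ell=h_\ell'^{-1}\gamma H(\Z_\ell)\gamma^{-1}h'_\ell,
\]
and $\Lambda$ is invariant under $h'_\ell$. This gives the asserted inequality with $\eta_{\ell,\ell'}=2(\eta_{\ell,\ell'}(h)+\eta_{\ell,\ell'}(h'))$.

Finally, suppose that $\gamma$ normalizes $H$. Let $\gamma_0\in SL_2(\Z)$ be its component on $\V_1$. Comparing components on $\V_1$, we see that $\gamma$ and $\gamma_0$ induce the same conjugation on $H$, and hence on its linear span $M_2(\Q)$. So $\gamma_0$ normalizes $\{X\in M_2(\Q):\cL X\subset\cL\}=R$. If $(c_0,d_0)$ is its lower row, then $N$ divides $c_0^2$ and $c_0d_0$, whence $\gamma_0\in\Gamma$. But $h'_\infty\in\gamma_0h_\infty B_1$, a contradiction. \qed

\begin{lemma}
There is a non-scalar self-adjoint $Z\in\mathrm{End}(V)$ of height $N^{O(1)}$, with denominators composed of primes dividing $2N$, that has the following property. For $\ell\in\mathcal P$, $n=n_\ell$ and $s\in(n/\ell)\Z$, the map
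\[
u_s:(x,y)\mapsto(x,y+sZx)
\]
is congruent modulo $n$ to a product of $O(1)$ elements of $H(\Z_\ell)\cup\gamma H(\Z_\ell)\gamma^{-1}$.
\end{lemma}

\textbf{Proof.} Let $\mathfrak h$ be the Lie algebra of $H$ and let $\mathrm{Sym}$ be the space of self-adjoint endomorphisms of $V$. As an $H$-module,
\[
\mathfrak{sp}(\V)=(\mathrm{Sym}\otimes\mathfrak h)\oplus(\mathfrak{so}(V)\otimes1).
\]
One of the two standard nilpotent generators of $\mathfrak h$ has a $\gamma$-conjugate $X\notin\mathfrak h$. Suppose that $X=1\otimes X_1+A\otimes1$ with $X_1\in\mathfrak h$ and $A\in\mathfrak{so}(V)$. Restricting to $\V_1$, we see that $X_1$ is nilpotent and non-zero. Then $0=X^2=2A\otimes X_1+A^2\otimes1$ forces $A=0$, which is impossible. So one of the three $\mathrm{Sym}$-components of $X$ is non-scalar. We call it $Z$.

Let $\Sigma\subset GL_8(\F_\ell)$ be generated by $H(\F_\ell)$ and $\gamma H(\F_\ell)\gamma^{-1}$. Let $\mathfrak s$ be the span of the $\Sigma$-conjugates of their Lie algebras. It is an $H(\F_\ell)$-module containing $X$. Since $\mathfrak h$ is absolutely irreducible and non-trivial, $\mathfrak s$ contains $Z\otimes\mathfrak h$, and in particular $u_1-1$. The spans of the conjugates by words of increasing length stabilize after at most $64$ steps. Hence $\mathfrak s$ has a basis $X_1,\dots,X_m$ consisting of conjugates of nilpotent elements of the two Lie algebras by words of bounded length.

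If $n=\ell^2$, then $u_s\equiv\prod_i(1+\ell t_iX_i)\pmod{\ell^2}$ for suitable $t_i$, and we are done.

Let $n=\ell$. The space $\mathfrak s$ is stable under conjugation by $1+tX_i$ for all $t$, so it is a Lie algebra spanned by nilpotent matrices. By Nori's theorem \cite[Theorem A]{No}, for large $\ell$ such an algebra is the Lie algebra of a connected group $\mathbf S$ that contains $\exp Y$ for every nilpotent $Y\in\mathfrak s$. Thus $\Sigma$ and $u_s$ lie in $\mathbf S(\F_\ell)$, a group of order at most $(\ell+1)^m$.

The polynomial map $(t_i)\mapsto\prod(1+t_iX_i)$ has injective differential at $0$. By B\'ezout's theorem it takes $\gg\ell^m$ values on $\F_\ell^m$. So words of bounded length fill a positive proportion of $\mathbf S(\F_\ell)$. It follows that $\Sigma$ has bounded diameter and bounded index. A subgroup of index less than $\ell$ contains every element of order $\ell$, and hence $u_s\in\Sigma$. \qed

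\section{Proof of Theorem 1}

Put $Z[x]=\frac12(x,Zx)$. Since $Z$ has height $N^{O(1)}=L^{O(1)}$, this form is a multiple of $\det$ modulo only $O(1)$ primes in $\mathcal P$. We discard these primes.

The element $u_s$ acts on $\mathcal S_n$ as multiplication by $e(-sZ[x]/n)$. Therefore
\[
\phi_\ell^Z=\frac1\ell\sum_{s\in(n/\ell)\Z/n\Z}(\phi_\ell-u_s\phi_\ell).
\]
By Lemmas 10 and 11, each $u_s$ changes $\Lambda$ by $O(\eta_{\ell,\ell'})$ in operator norm. Since $\|\phi_\ell\|\ll1$, we obtain
\[
\Lambda(\phi_\ell^Z,\phi_{\ell'}^Z)\ll\eta_{\ell,\ell'}\quad(\ell\ne\ell'),\qquad\Lambda(\phi_\ell^Z,\phi_\ell^Z)\ll\Lambda(\phi_\ell,\phi_\ell)+\eta_{\ell,\ell}.
\]
For the second bound we used that $\Lambda$ is positive semi-definite on $\mathcal S_n$.

To estimate the diagonal, let $\psi_1$ be defined like $\psi$, with $L^{-7}$ in place of $r$. One step of the Hecke correspondence changes $\m$ by a factor of at most $\ell^{1/2}$. Hence $\psi\,T_\ell^j\Theta=\psi\,T_\ell^j(\psi_1\Theta)$ for $j=1,2$. The function $\psi_1\Theta$ has non-zero weight and so has mean zero. By Lemmas 5 and 6(c) we have $\|\psi_1\Theta\|_2^2\lp1/\kappa$. Now \eqref{eichler} and Lemma 1 give
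\[
\sum_{\ell\in\mathcal P}\Lambda(\phi_\ell,\phi_\ell)\lp L/\kappa\le L^{3/2}.
\]

Choose complex numbers $z_\ell$ of modulus $1$ that align the integrals in Lemma 9. By Cauchy--Schwarz,
\[
\big(|\mathcal P|\,|c|\,S^2\big)^2\ll\Big\|\psi\sum_{\ell\in\mathcal P}z_\ell\Theta_{\phi_\ell^Z}\Big\|_2^2\lp L^{3/2}+L^2\cdot L^{-3/4}.
\]
By Lemma 4 we conclude that
\[
S^2\lp N^{1/2}L^{-1/4}=N^{1/2-1/2480}.
\]
This contradicts \eqref{suppose} if $\eps$ and $\eps_0$ are small enough. Theorem 1 is proved.

\section{Arbitrary characters}

We now prove Theorem 2, by comparing the theta function for $\chi$ with a positive one. By Lemma 3 we may assume $\kappa\ge1/2$. For a function $\phi$ on $(\Z/N\Z)^2$ put
\[
\Theta[\phi](h)=N^{1/2}\sum_{x\in R}\phi(x_{11},x_{22})\,\omega(h)\Phi(\sigma^{-1}x\sigma).
\]
In this section norms of such $\phi$ refer to the counting measure. The group $\Gamma'=\mathbf a(N)^{-1}SL_2(\Z)\mathbf a(N)$ contains $\Gamma$ with index at least $N$. We have $\Theta[\phi](\gamma h)=\Theta[\phi^\gamma](h)$ for $\gamma\in\Gamma'$. After the unitary Fourier transform in the first variable, $\phi\mapsto\phi^\gamma$ is the linear action of $SL_2(\Z/N\Z)$. Likewise, the action $(a,b)\mapsto(t^{-1}a,tb)$ of the units becomes scalar multiplication.

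The function $\xi(a,b)=\chi(b)$ lies in the $\chi$-eigenspace for the units, and $\|\xi\|\le N$. Its transform is supported on the generators of one cyclic subgroup of order $N$, whose stabilizer is $\Gamma$. So the $\xi^\gamma$ with $\gamma\in\Gamma\backslash\Gamma'$ are pairwise orthogonal. Writing $\E_\gamma$ for the mean over $\Gamma\backslash\Gamma'$, Bessel's inequality gives
\[
\E_\gamma|\Theta[\xi](\gamma h)|^2\le N\,\mathcal Q_\chi(h),\qquad\mathcal Q_\chi(h)=\sum_\phi|\Theta[\phi](h)|^2,
\]
where $\phi$ runs through an orthonormal basis of the $\chi$-eigenspace.

We may take each basis vector to be supported on one orbit of the units, where it has constant modulus. Let $h=\mathbf n(u)\mathbf a_vk$ with $k\in SO(2)$. Since $\Phi$ has pure weight, the triangle inequality shows that $\mathcal Q_\chi(h)\le\mathcal Q_1^+(\mathbf a_v)$. Here $\mathcal Q_1^+$ is formed with the trivial character and an admissible majorant of $|\Phi|$.

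To bound $\mathcal Q_1^+$, we use the basis whose transforms are the normalized characteristic functions of the sets of generators of cyclic subgroups. The basis vectors belonging to subgroups of order $N/d$ are the $\Gamma'$-translates of the normalized characteristic function of $\{(a,b):(b,N)=d\}$. There are $\lp N/d$ of them, and the squared normalizing factor is $\lp d/N^2$. By M\"obius inversion, the condition $(b,N)=d$ is a combination of additive characters whose coefficients have absolute sum $\lp1$. Lemma 5 therefore gives $\mathcal Q_1^+(\mathbf a_v)\lp N^{-1}\E_\gamma\alpha(\gamma\mathbf a_v)$.

In the standard fundamental domain for $\Gamma'$, the element $\mathbf a_v^{-1}h$ is bounded. Hence
\[
\E_\gamma|\Theta[\xi](\gamma h)|^2\lp\E_\gamma\alpha(\gamma h).
\]
The function $y'(h)=\mathrm{ht}(N\cdot hi)$ is $\Gamma'$-invariant and satisfies $y'\le y\le Ny'$. By Lemma 6(c),
\[
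\int_{y'\le Y}|\Theta[\xi]|^2\,d\nu\lp Y\qquad(Y\ge1).
\]
By Lemma 2, $\int_{y'\asymp Y}|F|^2d\nu\lp Y^{-1-\eps}$. Applying Cauchy--Schwarz in dyadic ranges and then Lemma 4, we arrive at
\[
|\varphi(\sigma)|^2\lp N^{1/2}\int|\Theta[\xi]\,F|\,d\nu\lp N^{1/2}.
\]
This proves Theorem 2.

\begin{thebibliography}{ELMW}
\bibitem[AT]{AT} E. Assing, R. Toma, \emph{The orbit method in number theory through the sup-norm problem for $GL(2)$}, arXiv:2503.06224.
\bibitem[BH]{BH} V. Blomer, R. Holowinsky, \emph{Bounding sup-norms of cusp forms of large level}, Invent. Math. 179 (2010).
\bibitem[Co]{Co} F. Comtat, \emph{Optimal sup norm bounds for newforms on $GL_2$ with maximally ramified central character}, arXiv:1905.03661.
\bibitem[ELMW]{ELMW} M. Einsiedler, E. Lindenstrauss, A. Mohammadi, A. Wieser, \emph{Effective equidistribution of semisimple adelic periods and representations of quadratic forms}, arXiv:2503.21068.
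\bibitem[EMV]{EMV} M. Einsiedler, G. Margulis, A. Venkatesh, \emph{Effective equidistribution for closed orbits of semisimple groups on homogeneous spaces}, Invent. Math. 177 (2009).
\bibitem[G\"o]{Go} F. G\"otze, \emph{Lattice point problems and values of quadratic forms}, Invent. Math. 157 (2004).
\bibitem[HT]{HT} G. Harcos, N. Templier, \emph{On the sup-norm of Maass cusp forms of large level. III}, Math. Ann. 356 (2013).
\bibitem[HL]{HL} J. Hoffstein, P. Lockhart, \emph{Coefficients of Maass forms and the Siegel zero}, Ann. of Math. 140 (1994).
\bibitem[HS]{HS} Y. Hu, A. Saha, \emph{Sup-norms of eigenfunctions in the level aspect for compact arithmetic surfaces, II: newforms and subconvexity}, Compos. Math. 156 (2020).
\bibitem[IS]{IS} H. Iwaniec, P. Sarnak, \emph{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. 141 (1995).
\bibitem[KNS]{KNS} I. Khayutin, P. Nelson, R. Steiner, \emph{Theta functions, fourth moments of eigenforms, and the sup-norm problem II}, Forum Math. Pi 12 (2024).
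\bibitem[KS]{KS} H. Kim, P. Sarnak, Appendix 2 to H. Kim, \emph{Functoriality for the exterior square of $GL_4$ and the symmetric fourth of $GL_2$}, J. Amer. Math. Soc. 16 (2003).
\bibitem[Li]{Li} X. Li, \emph{Upper bounds on $L$-functions at the edge of the critical strip}, Int. Math. Res. Not. (2010).
\bibitem[MV]{MV} P. Michel, A. Venkatesh, \emph{The subconvexity problem for $GL_2$}, Publ. Math. IH\'ES 111 (2010).
\bibitem[No]{No} M. Nori, \emph{On subgroups of $GL_n(\F_p)$}, Invent. Math. 88 (1987).
\bibitem[Sa]{Sa} A. Saha, \emph{Hybrid sup-norm bounds for Maass newforms of powerful level}, Algebra Number Theory 11 (2017).
\bibitem[Sh]{Sh} H. Shimizu, \emph{Theta series and automorphic forms on $GL_2$}, J. Math. Soc. Japan 24 (1972).
\bibitem[St]{St} R. Steiner, \emph{Theta functions, fourth moments of eigenforms, and the sup-norm problem III}, arXiv:2311.16255.
\bibitem[Te]{Te} N. Templier, \emph{Large values of modular forms}, Camb. J. Math. 2 (2014).
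\bibitem[Wa]{Wa} J.-L. Waldspurger, \emph{Sur les valeurs de certaines fonctions $L$ automorphes en leur centre de sym\'etrie}, Compositio Math. 54 (1985).
\bibitem[We]{We} A. Weil, \emph{Sur certains groupes d'op\'erateurs unitaires}, Acta Math. 111 (1964).
\end{thebibliography}

\end{document}
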